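\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\sP}{\mathcal P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bj}{\mathbf j}

\begin{document}

\begin{center}
{\Large\bf Independence of $3x+1$ Orbits along Linear Forms}

\bigskip
(Claude. Autonomous unpublished manuscript)

\bigskip
{\bf ABSTRACT}
\end{center}

We study the joint behavior of the $3x+1$ orbits of $u_1n+v_1,\dots,u_rn+v_r$. We prove that their fates are asymptotically independent, uniformly in the constant terms, provided that no ratio $u_i/u_j$ with $i\ne j$ has the form $2^a3^b$.

It follows that every sufficiently large integer is a sum of two integers whose orbits reach $1$, with an asymptotic formula for the number of representations. It also follows that, for any function $\omega(n)\to\infty$, almost every $n$ has a multiple $mn$ with $m\le\omega(n)$ whose orbit reaches $1$. The same assertion for some bounded $\omega$ is equivalent to the $3x+1$ Conjecture.

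\section{Introduction}

Let $T(n)=n/2$ for even $n$ and $T(n)=(3n+1)/2$ for odd $n$. Call a positive integer {\em convergent} if its orbit under $T$ contains $1$. The $3x+1$ Conjecture says that all positive integers are convergent; see \cite{La85} for background. Write $\sP(a)$ for the set of positive integers whose orbit contains $a$.

Crandall \cite{Cr78} showed that at least $x^\beta$ integers below $x$ are convergent, for some $\beta>0$. Krasikov \cite{Kr89} attacked the exponent with difference inequalities, and Wirsching \cite{Wi93} and Applegate and Lagarias \cite{AL95} developed his method. Krasikov and Lagarias \cite{KL03} reached $x^{0.84}$ for every $\sP(a)$ with $3\nmid a$. In another direction, Tao \cite{Ta22} proved that almost all orbits, in logarithmic density, attain almost bounded values.

Several preprints of 2026 go further. Mazur \cite{Ma26} announced that $\sP(a)$ has positive lower density when $3\nmid a$. Leen \cite{Le26b} showed that sets invariant under $T$ have a natural density. Duran \cite{Du26} proved that the orbits of $n$ and $n+1$ merge for almost all $n$, Leen \cite{Le26a} found the rate, and Petojevi\'c and Tamura \cite{PT26} extended this to other maps. For the preprints of Duran, Leen and Mazur we follow the accounts in \cite{PT26} and \cite{Pr}.

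These results concern one orbit, or orbits which merge. Here we treat orbits which do not merge, such as those of $n$ and $5n$, or of $n$ and $N-n$. We show that they are independent. This is the analogue for the $3x+1$ problem of the correlation conjectures of Hardy--Littlewood and Chowla, and it includes the binary cases. The precise statement is in \S2. With $\delta>0$ denoting the density of the convergent integers, it has the following consequences, proved in \S6.

\begin{itemize}
\item[(A)] Every large $N$ is a sum of two convergent integers, in $(\delta^2+o(1))N$ ways.
\item[(B)] If $\omega(n)\to\infty$, then almost every $n$ has a convergent multiple $mn$ with $1\le m\le\omega(n)$.
\item[(C)] The density of the $n$ for which given forms $u_in+v_i$, with $u_i>0$, are all convergent is $\delta^\kappa$. Here $\kappa$ is the number of classes of the $u_i$ modulo powers of $2$ and $3$. In particular every positive rational is a quotient of two convergent integers.
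\end{itemize}

Positive density alone gives (A) only with an unspecified number of summands. Statement (B) resembles Tao's theorem, but its conclusion is actual convergence to $1$, and it cannot be improved to a bounded multiplier without proving the Conjecture. There are versions of (A) and (C) for all the sets $\sP(a)$ with $3\nmid a$, and these would not follow even from the Conjecture.

The difficulty is that the orbits are driven by the same $\log_2n$ binary digits, while each takes about $4.8\log_2n$ steps to descend. There is far too little randomness for their parity sequences to be independent. We show that only a coarse statistic of those sequences matters, and that this statistic decouples at one scale after another.

\section{Main Result}

Call $f:\{1,2,\dots\}\to[-1,1]$ {\em invariant} if $f(T(n))=f(n)$ for all sufficiently large $n$. The indicator function of $\sP(a)$ is an example. Call nonzero integers $u,u'$ {\em equivalent} if $u/u'=2^a3^b$ with $a,b\in\Z$. Thus $1$, $-1$ and $5$ are pairwise inequivalent.

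\begin{theorem}\label{main}
Every invariant function $f$ has a mean value $M(f)$. Let $f_1,\dots,f_r$ be invariant, let $u_1,\dots,u_r$ be pairwise inequivalent nonzero integers, and let $C>0$. Then, as $X\to\infty$,
\begin{equation}\label{maineq}
\frac1X\sum_{n=1}^X\ \prod_{i=1}^r f_i(u_in+v_i)=\prod_{i=1}^rM(f_i)+o(1),
\end{equation}
uniformly over all integers $v_i$ such that $1\le u_in+v_i\le CX$ for $1\le n\le X$.
\end{theorem}

The existence of $M(f)$ is Leen's result; it comes out of the proof again. The hypothesis on the $u_i$ is needed, because fixed forms with equivalent slopes have merging orbits (Theorem \ref{fixed}).

We fix some notation. Put
$$\alpha=\log_23,\qquad \gamma=1-\alpha/2\approx0.2075,\qquad \rho=\frac{1+\sqrt3}{2\sqrt2}<0.97.$$
Let $w_j(y)\in\{0,1\}$ be the parity of $T^j(y)$, and let $\ell_j(y)=w_0(y)+\dots+w_{j-1}(y)$. We use two standard facts, the first due to Terras \cite{Te76}.

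\medskip
(T1) Two integers have the same first $k$ parities exactly when they are congruent modulo $2^k$, and $T^k(y+2^kz)=T^k(y)+3^{\ell_k(y)}z$. If $y$ is uniform modulo $2^k$, these parities are independent fair bits.

\medskip
(T2) We have $T^j(y)=3^{\ell_j(y)}2^{-j}y+e_j(y)$, where $e_0=0$ and $e_{j+1}=(3^{w_j}e_j+w_j)/2$. For uniform $y$ this gives $\E\sqrt{e_{j+1}}\le\rho\,\E\sqrt{e_j}+1$, so $\E\sqrt{e_j}\ll1$.

\medskip
We extend invariant functions to real arguments by $f(x)=f(\lfloor x\rfloor)$ for $x\ge1$ and $f(x)=0$ for $x<1$. The usual random model of $T$ is the operator
$$Pf(x)=\tfrac12f(x/2)+\tfrac12f(3x/2).$$
Thus $P^kf(x)=\E f(3^\ell2^{-k}x)$, with $\ell$ binomial of parameters $k$ and $\frac12$. Shifting this binomial law by $d$ changes it by $O(|d|/\sqrt k)$ in total variation.

Implied constants may depend on $r$, $C$, the $u_i$ and the invariant functions. The letter $c$ denotes a small positive constant which may change from line to line. An event is {\em negligible} if its probability is $O(k^{-A})$ for every $A$, where $k$ is the large parameter at hand.

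The proof of Theorem \ref{main} has three parts. In \S3 we show that $f(y)$ can usually be recovered from rough values of $y$ and $\ell_k(y)$. In \S4 we show that, given the rough position of $n$, the rough values of $\ell_k$ on the $r$ orbits are independent. This lets us replace each $f_i$ in \eqref{maineq} by $P^kf_i$. In \S5 we show that $P^Kf$ is nearly constant when $K$ covers almost the whole descent, and we finish the proof. In \S6 we apply the theorem to the sets $\sP(a)$.

\section{Merging of Nearby Orbits}

The first theorem is a form of the merging results of \cite{Du26,Le26a,PT26}. The chain on pairs of orbits and the use of a fractional moment are also found in that work. We give a proof of the version that we need.

\begin{theorem}\label{merge}
Let $t\ge2$, $d\ge0$ and $b$ be integers with $|b|\le3^dt^2$. Then $T^t(y)=T^t(3^dy+b)$ for all $y$ outside a union of residue classes modulo $2^t$ of density $O((d+1)t^{-1/2}\log^2t)$.
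\end{theorem}

\begin{proof}
We may assume $d\le\sqrt t$. Take $y$ uniform in the $2$-adic integers. At each time we write the two iterates as $z$ and $3^dz+b$, where now $(d,b)$ is a changing state determined by the past parities. By (T1), $z$ is uniform given the past. The next state is
$$
\begin{array}{c|c|c}
 & z\text{ even} & z\text{ odd}\\ \hline
b\text{ even} & (d,\ b/2) & (d,\ (3b+1-3^d)/2)\\
b\text{ odd} & (d+1,\ (3b+1)/2) & (d-1,\ (b-3^{d-1})/2)
\end{array}
$$
except that for $d=0$ the last entry is $(1,(1-3b)/2)$, with the two orbits exchanged. The orbits have merged when the state is $(0,0)$.

So $d$ is a reflected simple random walk which pauses while $b$ is even. A pause lasts $v_2((3^d-1)z+b)$ steps. For $d\ge1$ we have $v_2(3^d-1)\le\log_2d+2$, so the pause exceeds $\log_2d+2+m$ with probability at most $2^{-m}$. For $d=0$ and $b\ne0$ it is at most $\log_2|b|$.

Put $\beta=3^{-d}|b|$. In every case the next value satisfies $\beta'\le(3^w\beta+1)/2$, where $w$ is the parity of $z$. Hence, given the past,
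\begin{equation}\label{drift}
\E\sqrt{\beta'}\le\rho\sqrt\beta+1.
\end{equation}
The term $1$ can be omitted when $d=0$ and $b$ is even.

Let $b_1,b_2,\dots$ be the values of $b$ at the successive times when $d$ enters $0$, counting time zero if $d=0$ then. Once one of them is $0$, let all later ones be $0$. We show that this Markov chain is absorbed at a geometric rate.

Put $\theta=0.98$, $\rho_1=\rho/\theta<1$ and $V=\theta^d\sqrt\beta$. By \eqref{drift}, $\E V'\le\rho_1V+\theta^{d-1}$, and the last term can be omitted during a pause at $0$. Before it next enters $0$, the walk makes on average at most $2e$ visits to a level $e\ge1$, each of mean length $O(\log2e)$. So the terms $\theta^{d-1}$ incurred in this period have bounded expected sum. Optional stopping and Fatou's lemma give
\begin{equation}\label{drift2}
\E\sqrt{|b_1|}\le t+O(1),\qquad
\E\bigl(\sqrt{|b_{i+1}|}\bigm|b_i\bigr)\le\rho_1\sqrt{|b_i|}+O(1).
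\end{equation}

Every state $(0,b)$ can reach $(0,0)$. Indeed, by symmetry take $b>0$. If $b$ is even, move to $(0,b/2)$. If $b$ is odd, move to $(1,(3b+1)/2)$, halve until the second entry is an odd number $b'$, and move to $(0,(b'-1)/2)$. As $0\le(b'-1)/2<b$, induction applies.

Iterating \eqref{drift2} gives $\E(\sqrt{|b_{i+m}|}\mid b_i)\le\rho_1\sqrt{|b_i|}+C_1$ for all $m\ge1$, with $C_1$ fixed. Choose $B$ with $(1-\rho_1)\sqrt B\ge2C_1$. Then choose $m$ and $p>0$ so that from each $|b|\le B$ the chain is absorbed in $m$ steps with probability at least $p$. Set $U(0)=0$ and $U(b)=2C_1/p+\sqrt{|b|}$ for $b\ne0$. Considering $|b_i|\le B$ and $|b_i|>B$ separately, we get $\E(U(b_{i+m})\mid b_i)\le(1-c)U(b_i)$. Therefore $\Pb(b_N\ne0)\ll1/t$ for some $N=O(\log t)$.

It remains to bound the time taken. By \eqref{drift} and the estimates for pauses, except with probability $O(1/t)$, up to time $t$ we have $\beta\le t^6$ and all pauses before merging are $O(\log t)$. Then either the orbits merge or the walk makes $\gg t/\log t$ moves. In that many moves it enters $0$ at least $N$ times, except with probability $O((d+N)\sqrt{(\log t)/t})$.
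\end{proof}

\begin{theorem}\label{compare}
Let $f$ be invariant, let $k$ be large, and let $0\le m\le k$. Let $y\ge2^{3k-1}$ be a random integer which is uniform modulo $2^{2k}$. Let the integer $j$ and the real number $\zeta$ be functions of $y\bmod2^m$. Then the probability that
\begin{equation}\label{conds}
j\ge0,\qquad |j-\ell_m(y)|\le\Delta,\qquad |\zeta|\le k\,2^m3^{-\ell_m(y)},
\end{equation}
and yet $f(y)\ne f\bigl(3^j2^{-m}(y+\zeta)\bigr)$, is $O((\Delta+1)k^{-1/2}\log^2k)$.
\end{theorem}

\begin{proof}
By (T2), $e_m(y)\le k$ except with probability $O(k^{-1/2})$. Fix a class $y_0$ modulo $2^m$ satisfying this and \eqref{conds}. Write $y=y_0+2^mz$ and $\ell=\ell_m(y_0)$. Then $z$ is uniform modulo $2^k$, and
$$T^m(y)=3^\ell z+a,\qquad \lfloor3^j2^{-m}(y+\zeta)\rfloor=3^jz+a'$$
for fixed integers $a,a'$. By (T2),
$$3^{\min(j,\ell)}\,|3^{-\ell}a-3^{-j}a'|\le e_m(y_0)+k+1\le k^2 .$$
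So the two numbers form a pair as in Theorem \ref{merge}, with $d=|j-\ell|$ and $t=k$. All the iterates involved are at least $2^{k-2}$, so $f$ takes the same value on both numbers when they merge.
\end{proof}

We shall apply this theorem conditionally on auxiliary random variables, on which $j$ and $\zeta$ may also depend.

\section{Decoupling the Orbits}

The following theorem is the main step. It says that, on average over a short interval, the $r$ orbits behave like $r$ independent copies of the random model.

\begin{theorem}\label{block}
Fix invariant functions $f_1,\dots,f_r$ and integers $u_1,\dots,u_r$ prime to $6$. Let $k$ be large and put $H=\lfloor2^{\gamma k-k^{0.7}}\rfloor$. Let
$$\psi_i(x)=u_i3^{d_i}x+v_i,$$
with real $v_i$ and integers $0\le d_i\le k^{0.6}$. Suppose that for $i\ne i'$ either $u_i\ne u_{i'}$ or $|d_i-d_{i'}|\ge k^{0.52}$. Let $I$ be an interval of length at least $2^{3k}$ on which all $\psi_i\ge2^{3k}$. Then, for $x$ uniform in $I$ and $h$ uniform in $\{1,\dots,H\}$,
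\begin{equation}\label{blockeq}
\E_x\Bigl|\E_h\prod_{i=1}^rf_i(\psi_i(x+h))-\prod_{i=1}^rP^kf_i(\psi_i(x))\Bigr|\ll k^{-c}.
\end{equation}
\end{theorem}

After discarding a proportion $O(2^{-k})$ of $I$, we may write $x=n+\xi$, with $\xi$ uniform in $[0,1)$ and independent of $n$, and $n$ uniform modulo $2^{2k}$. Take an independent copy $h'$ of $h$, and consider the $2r$ integers
\begin{equation}\label{list}
y_i=\lfloor\psi_i(x+h)\rfloor,\qquad y_i'=\lfloor\psi_i(x+h')\rfloor\qquad(1\le i\le r).
\end{equation}
Given $\xi,h,h'$, each is an affine function of $n$ with odd slope. So its parity $w_j$ is a fair bit given $\xi,h,h'$ and $n\bmod2^j$. At each time all $2r$ parities are determined by the same new bit of $n$. We show that they are nevertheless uncorrelated over time.

Divide the times $0\le j<k$ into blocks of length $q=\lfloor k^{0.1}\rfloor$, the last one possibly shorter.

\begin{lemma}\label{cross}
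For any two different entries $y,y'$ of the list \eqref{list},
$$\sum_{J}\E\Bigl|\sum_{j\in J}(-1)^{w_j(y)+w_j(y')}\Bigr|\ll k^{29/30},$$
where $J$ runs over the blocks.
\end{lemma}

\begin{proof}
Write $y=u3^dn+v$ and $y'=u'3^{d'}n+v'$, where the integers $v,v'$ depend only on $\xi,h,h'$. Put
$$D_j=d+\ell_j(y)-d'-\ell_j(y').$$
This is a simple random walk which pauses while the two parities agree. By (T1) and (T2), outside an event of probability $O(k^{-2})$ both orbits satisfy
\begin{equation}\label{typ}
e_j\le k^6,\qquad|\ell_j-j/2|\le k^{0.51}\qquad(0\le j\le k).
\end{equation}
In that case $|D_j|\le2k^{0.6}$. We need only consider blocks which begin at a time $j$ with $k^{0.8}\le j\le k-k^{0.8}$, and from now on $j$ lies in this range.

\medskip\noindent{\em Blocks beginning with $|D_j|\ge q$.}
Fix $\xi,h,h',j$ and integers $\ell,\ell'\ge0$ for which $D=d+\ell-d'-\ell'$ satisfies $q\le|D|\le2k^{0.6}$. By symmetry take $D>0$. We claim that
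\begin{equation}\label{pair}
\bigl(\lfloor3^\ell2^{-j}y\rfloor,\ \lfloor3^{\ell'}2^{-j}y'\rfloor\bigr)\bmod2^q
\end{equation}
takes each value with probability $O(4^{-q})$.

To see this, note that $z=3^{d'+\ell'}n/2^{j+q}$ modulo $1$ is uniform on a grid of $2^{j+q}$ points. Prescribing \eqref{pair} confines $u3^Dz$ and $u'z$ to given arcs of length $2^{-q}$. The second condition confines $z$ to $|u'|$ arcs of length $2^{-q}/|u'|$. Since $3^D\ge|u'|2^q$, these meet $O(3^D2^{-q})$ of the arcs of length $2^{-q}/(|u|3^D)$ allowed by the first condition. Since $2^j\ge|u|3^D$, each of the latter contains $O(2^j3^{-D})$ grid points. The claim follows.

Call a pair of residues modulo $2^q$ {\em bad} if, over their first $q$ parities, the sum of $(-1)^{w+w'}$ exceeds $q^{2/3}$ in absolute value. By (T1) and Hoeffding's inequality, the proportion of bad pairs is at most $2\exp(-q^{1/3}/2)$. By (T2) and \eqref{typ}, the pair $(T^j(y),T^j(y'))$ is one of the pairs \eqref{pair}, shifted by integers of size at most $k^6+1$. There are only $k^{O(1)}$ choices for $j,\ell,\ell'$ and the shifts. So, apart from a negligible event, no block of this kind begins with a bad pair. These blocks contribute $O(kq^{-1/3})=O(k^{29/30})$.

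\medskip\noindent{\em Blocks beginning with $|D_j|<q$.}
We show that, apart from a negligible event, every pause starting from a time $j$ with $|D_j|<q$ lasts at most $3q$ steps.

Given the past, $T^j(y)-T^j(y')$ is an affine function of the remaining digits of $n$, with slope
$$u3^{d+\ell_j(y)}-u'3^{d'+\ell_j(y')}.$$
If this slope is nonzero, its $2$-adic valuation is at most $2q$, because $|D_j|<q$. The pause then exceeds $3q$ with probability at most $2^{-q}$.

The slope vanishes only if $u=u'$ and $D_j=0$. If $y$ and $y'$ come from different forms, then $|d-d'|\ge k^{0.52}$, and \eqref{typ} rules this out. So let $y=y_i$ and $y'=y_i'$. With $\ell=\ell_j(y)=\ell_j(y')$ we have
$$T^j(y)-T^j(y')=\lambda(h-h')+O(k^6),\qquad\lambda=u3^{d+\ell}2^{-j}.$$
For each fixed $j$ and $\ell$ allowed by \eqref{typ}, $\log_2|\lambda|=-\gamma j+O(k^{0.6})$. Hence $|\lambda|\le1$ and $|\lambda|H\ge2^q$. The probability that $\lambda(h-h')$ lies within $O(k^6)$ of a multiple of $2^q$ is therefore $O(k^62^{-q})$. Summing over $j$ and $\ell$, we see that these pauses are shorter than $q$ apart from a negligible event.

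A simple random walk of at most $k$ moves visits $(-q,q)$ on average $O(q\sqrt k)$ times. So the expected number of times $j$ with $|D_j|<q$ is $O(q^2\sqrt k)$. The blocks of this kind contribute $O(q^3\sqrt k)=O(k^{0.8})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Put $\eta=1/(100(r+1))$ and $\Delta=k^{1/2-\eta}$. Let $\Phi$ be a function on $\mathbb R^{2r}$ whose derivatives of order $m\le3$ are $O(\Delta^{-m})$. We first show that
\begin{equation}\label{clt}
\E\,\Phi\bigl(\ell_k(y_1),\dots,\ell_k(y_r')\bigr)=\E\,\Phi(\ell^{(1)},\dots,\ell^{(2r)})+O(k^{-1/30+2\eta}),
\end{equation}
where the $\ell^{(i)}$ are independent binomials of parameters $k$ and $\frac12$.

We use Lindeberg's replacement method. Let $S_j$ be the vector with coordinates $\ell_j(y)-j/2$, for $y$ in the list \eqref{list}. It is a martingale. Let $B_j$ be an independent walk with independent coordinates and steps $\pm\frac12$. Let $\Phi_0$ be $\Phi$ translated by $k/2$ in each coordinate. For a block $[j,j')$, compare
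$$\E\,\Phi_0(S_{j'}+B_{k-j'})\quad\text{and}\quad\E\,\Phi_0(S_j+B_{k-j})$$
by Taylor expansion about $S_j+B_{k-j'}$. The terms of first order have mean zero, and the diagonal terms of second order have equal means. By the martingale property, each off-diagonal term is bounded by $O(\Delta^{-2})$ times the corresponding term of Lemma \ref{cross}. The remainder is $O(q^3\Delta^{-3})$. Summing over the blocks gives the error $O(k^{29/30}\Delta^{-2}+kq^2\Delta^{-3})$, which proves \eqref{clt}.

Now fix a smooth function $\phi\ge0$ supported in $[-1,1]$ with $\phi(0)>0$. Let $\nu_1,\dots,\nu_r$ be independent random integers with $\Pb(\nu_i=j)$ proportional to $\phi(j/\Delta)$. For $\bj\in\Z^r$ put
$$p_x(\bj)=\Pb\bigl(\ell_k(y_i)+\nu_i=j_i\text{ for all }i\bigm|x\bigr).$$
Let $p(\bj)$ be the same probability with independent binomials in place of the $\ell_k(y_i)$. Then $\Delta^{2r}\E_xp_x(\bj)^2$ and $\Delta^r\E_xp_x(\bj)$ both have the form of the left side of \eqref{clt}. Hence
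$$\E_x\bigl(p_x(\bj)-p(\bj)\bigr)^2\ll\Delta^{-2r}k^{-1/30+2\eta}.$$
The $\bj$ with some $|j_i-k/2|>\sqrt k\log k$ have negligible total mass for both $\E_xp_x$ and $p$. Applying Cauchy's inequality to the others gives
\begin{equation}\label{tv}
\E_x\sum_{\bj}|p_x(\bj)-p(\bj)|\ll(k^\eta\log k)^r\,k^{-1/60+\eta}\ll k^{-1/200}.
\end{equation}

Finally apply Theorem \ref{compare} to $y_i$, conditionally on $\xi,h,\nu_i$, with
$$m=k,\qquad j=\ell_k(y_i)+\nu_i,\qquad\zeta=\psi_i(x)-y_i.$$
This $\zeta$ does not depend on $n$, and it is $O(3^{d_i}H)$. So \eqref{conds} holds apart from a negligible event. Thus $f_i(\psi_i(x+h))=f_i(3^j2^{-k}\psi_i(x))$ except with probability $O(k^{-\eta}\log^2k)$. It follows that the first term in \eqref{blockeq} differs by $O(k^{-c})$, on average over $x$, from
$$\sum_{\bj}p_x(\bj)\prod_if_i\bigl(3^{j_i}2^{-k}\psi_i(x)\bigr).$$
By \eqref{tv} we may replace $p_x$ by $p$. The law $p$ is within $O(\Delta/\sqrt k)$ of a product of binomial laws in total variation. This yields $\prod_iP^kf_i(\psi_i(x))$.
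\end{proof}

\section{Averages Over Many Scales}

Theorem \ref{block} can be iterated as long as the spread in the exponents $d_i$ is small compared with the logarithm of the current size. This takes us from size $2^L$ to size about $2^{L^{0.87}}$. The next theorem shows that no more is needed.

\begin{theorem}\label{tail}
For each invariant $f$ there is a number $M(f)$ such that
$$\E_{x\in[2^L,2^{L+1}]}\,|P^Kf(x)-M(f)|\to0\qquad(L\to\infty),$$
uniformly over integers $K$ with $\frac12L^{0.87}\le L-\gamma K\le3L^{0.87}$.
\end{theorem}

\begin{proof}
For a function $g$ on $(0,\infty)$ and real $s$, define $g^{[s]}$ on $\mathbb R/\Z$ by $g^{[s]}(t)=g(2^\tau)$, where $\tau\in[s,s+1)$ and $\tau\equiv t$. Let $\|\cdot\|$ be the norm of $L^2(\mathbb R/\Z)$. Then $\|g^{[s]}\|^2$ is comparable to the mean of $g^2$ on $[2^s,2^{s+1}]$. Let $R$ be the unitary operator given by the rotation $t\mapsto t+\alpha$, and put $A_N=N^{-1}\sum_{j=0}^{N-1}R^j$. Note that
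\begin{equation}\label{dil}
g(x)=f(3^j2^{-m}x)\quad\text{implies}\quad g^{[s]}=R^jf^{[s+j\alpha-m]}.
\end{equation}

\medskip\noindent{\em Step 1: short descents.}
If $0\le s-s'\le s^{0.7}$, and $j\ge0$ is an integer within $5$ of $(s-s')/(2\gamma)$, then
\begin{equation}\label{short}
\|f^{[s]}-R^jf^{[s']}\|\ll s^{-c}.
\end{equation}
Indeed, let $m_0=\lfloor s-s'+j\alpha\rfloor=2j+O(1)$. At each point $f^{[s']}$ agrees with $f^{[s+j\alpha-m]}$ for $m=m_0$ or $m=m_0+1$. For these two values apply Theorem \ref{compare}, with $x$ uniform in $[2^s,2^{s+1}]$ and
$$y=\lfloor x\rfloor,\qquad\zeta=x-y,\qquad k=\lfloor s/3\rfloor,\qquad\Delta=k^{0.4}.$$
Since $m\ll k^{0.7}$ and $\E\,3^{\ell_m}2^{-m}=1$, conditions \eqref{conds} fail with probability $O(1/k)$. Now \eqref{dil} gives \eqref{short}.

\medskip\noindent{\em Step 2: long descents.}
Let $0.94s\le s'\le0.99s$. We claim that there is a convex combination $Q$ of integer powers of $R$ such that, for all $N$,
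\begin{equation}\label{long}
\|A_Nf^{[s]}-QA_Nf^{[s']}\|\ll s^{-c}+s^{0.55}/N.
\end{equation}
Put $k=\lfloor(s-s')/\gamma\rfloor\le s/3$ and $D=\lfloor k^{0.55}\rfloor$, and define
$$G(x)=\frac1D\sum_{d=0}^{D-1}f(3^dx),\qquad\widetilde G(x)=\frac1D\sum_{d=0}^{D-1}P^kf(3^dx).$$
Apply Theorem \ref{block} on $I=[2^s,2^{s+1}]$ to the single forms $3^dx$ and to the pairs $(3^dx,3^{d'}x)$. All but a proportion $O(k^{-0.03})$ of the pairs satisfy its hypothesis. We find that, on average over $x$, the quantities $\E_hG(x+h)$ and $\E_hG(x+h)^2$ are within $O(k^{-c})$ of $\widetilde G(x)$ and $\widetilde G(x)^2$. Hence
$$\E_{x,h}\bigl(G(x+h)-\widetilde G(x)\bigr)^2\ll k^{-c}.$$
For $|\ell-k/2|\le k^{0.51}$ we have $3^{d+\ell}2^{-k}H\le2^{-k^{0.7}/2}$. So replacing $x$ by $x+h$ changes $\lfloor3^{d+\ell}2^{-k}x\rfloor$ only for a negligible set of $x$. We may therefore replace $\widetilde G(x)$ by $\widetilde G(x+h)$, and we conclude that $\|G^{[s]}-\widetilde G^{[s]}\|\ll s^{-c}$.

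By \eqref{dil},
$$G^{[s]}=\E_d\,R^df^{[s+d\alpha]},\qquad\widetilde G^{[s]}=\E_{d,\ell}\,R^{d+\ell}f^{[s+(d+\ell)\alpha-k]}.$$
By \eqref{short}, each term on the left is within $O(s^{-c})$ of $R^jf^{[s]}$ for some $j=O(D)$. Also $A_NR^j-A_N$ has operator norm at most $2j/N$. On the right the scale is $s'+O(s^{0.6})$ apart from a negligible set of $\ell$. So, by \eqref{short} again, $\widetilde G^{[s]}$ is within $O(s^{-c})$ of some $Qf^{[s']}$. This proves \eqref{long}.

\medskip\noindent{\em Step 3: iteration.}
Let $s\ge2s_0$, with $s_0$ large. Join $s$ to $s_0$ by a geometric progression with ratio in $[0.94,0.99]$, and apply \eqref{long} along it. For some convex combination $Q$ of powers of $R$,
\begin{equation}\label{iter}
\|A_Nf^{[s]}-QA_Nf^{[s_0]}\|\ll s_0^{-c}+s^{0.55}/N.
\end{equation}
Integrating and letting $N\to\infty$ gives $\int f^{[s]}=\int f^{[s_0]}+O(s_0^{-c})$. So these integrals tend to a limit $M=M(f)$. Since $\alpha$ is irrational, the mean ergodic theorem gives $A_Nf^{[s_0]}\to\int f^{[s_0]}$ in norm for fixed $s_0$. As $s_0$ is arbitrary, \eqref{iter} shows that
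\begin{equation}\label{wide}
\|A_Nf^{[s]}-M\|\to0\quad\text{as }s\to\infty,\text{ uniformly for }N\ge s^{0.56}.
\end{equation}

\medskip\noindent{\em Step 4: conclusion.}
Put $g=P^Kf$ and $N=\lfloor L^{0.49}\rfloor$. By \eqref{dil},
$$g^{[L]}=\E_\ell\,R^\ell f^{[s_\ell]},\qquad s_\ell=L+\ell\alpha-K.$$
Apart from a negligible set of $\ell$ we have $s_\ell\asymp L^{0.87}$, and then $N\ge s_\ell^{0.56}$. So \eqref{wide} gives $\|A_Ng^{[L]}-M\|\to0$.

For $0\le n<N$ put $d=\lfloor\gamma n\rfloor$ and $j=n-d$. Then $j$ is within $1/\gamma<5$ of $d\alpha/(2\gamma)$. Since $d=o(\sqrt K)$, we have $g(3^dx)=g(x)+o(1)$ uniformly in $x$. By \eqref{dil} and \eqref{short}, with errors $o(1)$ in norm,
$$g^{[L]}\approx\E_\ell\,R^{\ell+d}f^{[s_\ell+d\alpha]}\approx\E_\ell\,R^{\ell+d+j}f^{[s_\ell]}=R^ng^{[L]}.$$
Averaging over $n$ gives $\|g^{[L]}-A_Ng^{[L]}\|\to0$, and the theorem follows.
\end{proof}

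We can now assemble the results of \S3--\S5.

\begin{proof}[Proof of Theorem \ref{main}]
We prove \eqref{maineq} with the numbers $M(f_i)$ of Theorem \ref{tail}. The case $r=1$ then shows that they are the mean values.

Put $L=\log_2X$. If $2^a$ exactly divides $u_i$, replace $u_in+v_i$ by its image under $T^a$. By (T1) this is again a linear form, now with odd slope, and $f_i$ is unchanged on it for all but $O(1)$ values of $n$. So, changing notation, the forms are $\psi_i(n)=u_i3^{d_i}n+v_i$, where the $u_i$ are distinct and prime to $6$, and the $d_i$ are bounded.

After discarding $O(X/L)$ values of $n$, we may work on an interval $I$ on which $X/L\le\psi_i\ll X$. By Theorem \ref{compare} with $m=j=0$, we may replace the integer variable by a real one. The left side of \eqref{maineq} is then $\mathcal C(0)+o(1)$, where
$$\mathcal C(K)=\E_{x\in I}\prod_iP^Kf_i(\psi_i(x)).$$

Suppose that $s=L-\gamma K\ge2L^{0.87}$, and put $k=\lfloor s/4\rfloor$. We have
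$$\mathcal C(K)=\E_{\ell_1,\dots,\ell_r}\E_{x\in I}\prod_if_i\bigl(3^{\ell_i}2^{-K}\psi_i(x)\bigr),$$
with independent binomials $\ell_i$ of parameters $K$ and $\frac12$. Apart from a negligible event, all $|\ell_i-K/2|\le L^{0.51}$. Fix such values, let $\ell_*$ be the least, and substitute $x'=3^{\ell_*}2^{-K}x$. The slopes become $u_i3^{d_i+\ell_i-\ell_*}$, with exponents between $0$ and $k^{0.6}$. The length of the new interval and the values of the forms are $2^{s+O(L^{0.51})}$, which exceeds $2^{3k}$.

So Theorem \ref{block} applies. The shift by $h$ changes the average over $x'$ by at most $O(2^{-k})$. Averaging over the $\ell_i$ we obtain
$$\mathcal C(K)=\mathcal C(K+k)+O(s^{-c}).$$

Start at $K=0$ and repeat until $s<2L^{0.87}$. The values of $s$ decrease geometrically, so $\mathcal C(0)=\mathcal C(K)+o(1)$ for some $K$ with $L^{0.87}\le L-\gamma K\le2L^{0.87}$. Each $\psi_i(x)$ has density $O(1/X)$ and lies in dyadic intervals $[2^{L'},2^{L'+1}]$ with $L'=L+O(\log L)$, of total length $O(X)$. By Theorem \ref{tail}, $\E_{x\in I}|P^Kf_i(\psi_i(x))-M(f_i)|\to0$. Hence $\mathcal C(K)=\prod_iM(f_i)+o(1)$.
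\end{proof}

\section{$3x+1$ Predecessor Sets}

By Theorem \ref{main}, $\sP(a)$ has a natural density $\delta(a)$. The applications need its positivity, which is the result announced by Mazur \cite{Ma26}. So that they rest on published work only, we deduce it from Tao's mixing theorem.

\begin{theorem}\label{pos}
If $3\nmid a$, then $\delta(a)>0$.
\end{theorem}

\begin{proof}
For a word $\ba=(a_1,\dots,a_n)$ of positive integers put
$$|\ba|=\sum_ia_i,\qquad W(\ba)=3^n2^{-|\ba|},\qquad F(\ba)=\sum_{i=1}^n3^{i-1}2^{-(a_1+\dots+a_i)}.$$
Give $\ba$ the probability $2^{-|\ba|}$, and for $y\in\Z_3$ let $\mu_n(y)=3^n\,\Pb(F(\ba)\equiv y\bmod3^n)$. Tao's theorem \cite[Proposition 1.14]{Ta22} states that, for every $A$ and all $1\le m\le n$,
\begin{equation}\label{tao}
\int_{\Z_3}|\mu_n-\mu_m|\ll_Am^{-A}.
\end{equation}

When $y\equiv F(\ba)\bmod3^n$, put $y_\ba=(y-F(\ba))/W(\ba)$. This results from applying the maps $z\mapsto(2^{a_i}z-1)/3$ to $y$ in turn. If $y$ is a positive odd integer, then so is $y_\ba$, and $T^{|\ba|}(y_\ba)=y$. Different words of one length give different integers. The same holds for words of all lengths if $y$ is not periodic.

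For a set $\sA$ of words of length $n$ define $\sL_\sA g(y)=\sum W(\ba)g(y_\ba)$, summed over those $\ba\in\sA$ for which $y_\ba$ is defined. Then $\int\sL_\sA g=\Pb(\sA)\int g$, and concatenation of words corresponds to composition of operators. If $\sA$ contains all words of length $n$, then $\sL_\sA\mu_t=\mu_{n+t}$.

Suppose that every word of $\sA$ satisfies
\begin{equation}\label{good}
1.9n\le|\ba|\le3n,\qquad F(\ba)\le n.
\end{equation}
Let $g$ have period $3^t$ with $t\le n/10$, and let $y$ be a positive odd integer. For each value of $|\ba|$, the $y_\ba$ are distinct integers in an interval of length $n/W(\ba)\ge3^t$. Therefore
\begin{equation}\label{dist}
|\sL_\sA g(y)|\ll n^2\int|g|.
\end{equation}

Take $n_0$ large, and put $t_j=\lfloor n_j/100\rfloor$ and $n_{j+1}=n_j+t_j$. Let $\sA_0$ be the set of words of length $n_0$ satisfying \eqref{good}. Then $\Pb(\sA_0)\ge\frac12$, by the law of large numbers and the almost sure convergence of the series $F$. Let $\sB_j$ be the set of words $\mathbf b$ of length $t_j$ with $1.9t_j\le|\mathbf b|\le3t_j$, and let $\sA_{j+1}=\sA_j\sB_j$. Since
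$$F(\ba\mathbf b)=F(\ba)+W(\ba)F(\mathbf b)\le F(\ba)+1,$$
all the $\sA_j$ satisfy \eqref{good}.

Put $m_j=\sL_{\sA_j}\mu_{t_j}$. The function $\sL_{\sB_j}\mu_{t_{j+1}}-\mu_{t_j}$ has period $3^{t_j+t_{j+1}}$. By \eqref{tao} and Chernoff's bound its $L^1$ norm is $O(n_j^{-3})$. So \eqref{dist} gives $m_{j+1}(y)=m_j(y)+O(1/n_j)$ for every positive odd $y$.

As $\int m_0\ge\frac12$, there is a residue class modulo a power of $3$ on which $m_0\ge\frac12$. For positive odd $y$ in this class, all $m_j(y)\ge\frac13$. If $n_j+t_j\le n\le n_{j+1}+t_{j+1}$, then by \eqref{tao} and \eqref{dist} once more,
$$\mu_n(y)\ge\sL_{\sA_j}\mu_{n-n_j}(y)\ge m_j(y)-O(1/n_j)\ge\tfrac14 .$$

Since $2$ is a primitive root modulo every power of $3$, this class contains infinitely many integers $y=(2^ba-1)/3$ with $b\ge1$. They are odd and lie in $\sP(a)$. Only finitely many can be periodic, so choose one which is not.

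Words with $|\ba|>10n$ contribute at most $3^n\Pb(|\ba|>10n)\le9^n(2/3)^{10n}=o(1)$ to $\mu_n(y)$. Also $1/y_\ba\ge W(\ba)/y$. So for every large $n$ the words of length $n$ give elements of $\sP(a)$ below $2^{10n}y$ whose reciprocals have sum at least $1/(5y)$. These elements are all distinct. Hence $\sP(a)$ has positive lower logarithmic density, and $\delta(a)>0$.
\end{proof}

\begin{theorem}\label{goldbach}
Let $a$ and $b$ be positive integers not divisible by $3$. Then
$$\#\{1\le n<N:\ n\in\sP(a),\ N-n\in\sP(b)\}=(\delta(a)\delta(b)+o(1))N,$$
and the constant is positive. In particular, every sufficiently large integer is a sum of two convergent integers.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the forms $n$ and $N-n$, and use Theorem \ref{pos}.
\end{proof}

For fixed forms we obtain a complete description of the correlations.

\begin{theorem}\label{fixed}
Let $f_1,\dots,f_r$ be invariant, and fix integers $u_i>0$ and $v_i$. Then $\prod_if_i(u_in+v_i)$ has mean value
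$$\prod_EM\Bigl(\prod_{i\in E}f_i\Bigr),$$
where $E$ runs over the classes of indices with equivalent slopes $u_i$.
\end{theorem}

\begin{proof}
Remove the powers of $2$ from the slopes as in the proof of Theorem \ref{main}. Two forms in one class then become $y$ and $3^dy+b$, with $d,b$ fixed and $y$ a form of odd slope. By Theorem \ref{merge}, every invariant function agrees on them for a set of $n$ of density one. So we may replace the forms in each class by a single one. Products of invariant functions are invariant, and Theorem \ref{main} applies.
\end{proof}

This contains statement (C). Statement (B) is part of the next result.

\begin{theorem}\label{mult}
Let $\kappa(Y)$ be the number of positive integers up to $Y$ which are prime to $6$. The set of $n$ such that $mn$ is not convergent for any $1\le m\le Y$ has density $(1-\delta(1))^{\kappa(Y)}$. Consequently:

{\rm(1)} If $\omega(n)\to\infty$, then the $n$ having a convergent multiple $mn$ with $1\le m\le\omega(n)$ have density one.

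{\rm(2)} The conclusion of {\rm(1)} holds for some bounded $\omega$ if and only if the $3x+1$ Conjecture is true.
\end{theorem}

\begin{proof}
The formula follows from Theorem \ref{fixed}. Since $\delta(1)>0$, letting $Y\to\infty$ gives (1). If the conclusion holds for a bounded $\omega$, then $\delta(1)=1$. The orbit of a counterexample would contain some $a$ not divisible by $3$, and $\sP(a)$ would be a set of positive density disjoint from $\sP(1)$. So there is no counterexample. The converse is clear.
\end{proof}

The uniformity in Theorem \ref{main} also settles systems in several variables, with no condition on powers of $2$ and $3$.

\begin{theorem}\label{systems}
Let $\Psi_1,\dots,\Psi_r$, with $r\ge2$, be affine forms on $\Z^m$ with integer coefficients. Suppose that their linear parts are fixed, nonzero and pairwise non-proportional. Let $\Omega$ be the set of lattice points of a convex subset of $[-X,X]^m$, and suppose that $1\le\Psi_i\le CX$ on $\Omega$. Then, for invariant $f_1,\dots,f_r$,
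$$\sum_{\mathbf n\in\Omega}\prod_if_i(\Psi_i(\mathbf n))=|\Omega|\prod_iM(f_i)+o(X^m).$$
\end{theorem}

\begin{proof}
Take distinct large primes $p_1,\dots,p_r$. By the Chinese remainder theorem there is $\mathbf e\in\Z^m$ such that, for each $i$, the prime $p_i$ divides the value at $\mathbf e$ of the $i$th linear part and of no other. These values are nonzero and pairwise inequivalent. Split $\Omega$ into $O(X^{m-1})$ progressions with difference $\mathbf e$. Those of length below $\epsilon X$ contribute $O(\epsilon X^m)$, and Theorem \ref{main} applies uniformly to the rest. Now let $\epsilon\to0$.
\end{proof}

Thus $\sP(a)$ contains the same number of arithmetic progressions of each length, and of solutions of $x+y=z$, as a random set of its density, to leading order. Likewise all the Gowers norms of $f-M(f)$ on $[1,X]$ tend to zero.

We end with the limits of these results. They do not prove the $3x+1$ Conjecture, and they give no numerical value for $\delta(1)$. Theorem \ref{main} has no error rate as stated, because Step 3 of \S5 uses the mean ergodic theorem. So Theorem \ref{goldbach} comes with no explicit threshold.

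We have also not treated forms with equivalent slopes whose constant terms grow with $X$, such as $n$ and $n+v$. When $v$ is divisible by a high power of $2$, the two parity sequences agree for a long time and Lemma \ref{cross} fails. It would be of interest to determine these correlations for every $v$.

\begin{thebibliography}{99}

\bibitem{AL95} D. Applegate and J. C. Lagarias, Density bounds for the $3x+1$ problem II. Krasikov inequalities, {\em Math. Comp.} 64 (1995), 427--438.

\bibitem{Cr78} R. E. Crandall, On the ``$3x+1$'' problem, {\em Math. Comp.} 32 (1978), 1281--1292.

\bibitem{Du26} Said Duran, Consecutive integers coalesce with density one under the Collatz map: a formally verified proof of a conjecture of Gao, preprint, September 2026.

\bibitem{Kr89} I. Krasikov, How many numbers satisfy the $3x+1$ conjecture?, {\em Internat. J. Math. Math. Sci.} 12 (1989), 791--796.

\bibitem{KL03} I. Krasikov and J. C. Lagarias, Bounds for the $3x+1$ problem using difference inequalities, {\em Acta Arith.} 109 (2003), 237--258.

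\bibitem{La85} J. C. Lagarias, The $3x+1$ problem and its generalizations, {\em Amer. Math. Monthly} 92 (1985), 3--23.

\bibitem{Le26a} Leen, Exact rates in Collatz synchronization, preprint, October 2026.

\bibitem{Le26b} Leen, preprint, 2026, Theorem 2 (natural density of invariant sets), as quoted in \cite[\S1]{PT26}.

\bibitem{Ma26} L. Mazur, preprint, 2026 (positive lower density of predecessor sets), as quoted in \cite[\S7.5]{Pr}.

\bibitem{PT26} A. Petojevi\'c and S. Tamura, Coalescence of orbits, natural density of invariant sets and primes for Collatz-type maps, arXiv:2611.39424.

\bibitem{Pr} S. Pratiher, Residue automata modulo $3^k$, Syracuse random variables, and terminal-branch bias in Collatz trajectories, arXiv:1608.03600, revised version.

\bibitem{Ta22} T. Tao, Almost all orbits of the Collatz map attain almost bounded values, {\em Forum Math. Pi} 10 (2022), e12.

\bibitem{Te76} R. Terras, A stopping time problem on the positive integers, {\em Acta Arith.} 30 (1976), 241--252.

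\bibitem{Wi93} G. J. Wirsching, An improved estimate concerning $3n+1$ predecessor sets, {\em Acta Arith.} 63 (1993), 205--210.

\end{thebibliography}

\end{document}
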